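\documentclass[reqno,12pt]{amsart}
\usepackage[hmargin=27mm,top=24mm,bottom=24mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Sign changes of ergodic sums over Euclidean balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorems of Hal\'asz and Shneiberg on the sign of the remainder in Birkhoff's theorem to Wiener's ergodic theorem for balls, in every dimension and for every integrable function. For stationary ergodic point processes the conclusion holds at all centres simultaneously. The corresponding statement for cubes is false.
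\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be an ergodic transformation of a probability space, let $f$ be a real integrable function of mean zero, and put $S_N=\sum_{n=1}^N f(T^n\omega)$. Birkhoff's theorem gives $S_N=o(N)$ almost surely, and nothing better holds in general. Much more is known about the sign of $S_N$. It follows from a theorem of Kesten \cite{Kesten} that, almost surely, $S_N$ does not tend to $+\infty$. Krygin \cite{Krygin} and Atkinson \cite{Atkinson} showed that it returns to every neighbourhood of zero, and Hal\'asz \cite[Theorem 4]{Halasz} that it is neither eventually positive nor eventually negative. For flows, Shneiberg \cite{Shneiberg} proved that the corresponding integral vanishes at arbitrarily large times, a result recently refined by Ryzhikov \cite{Ryzhikov}.

Mondal, Rosenblatt and Wierdl \cite[\S1]{MRW} have asked, for a general almost surely convergent averaging process, whether the averages lie strictly above and strictly below their limit infinitely often. For Birkhoff sums they identified the exceptions, which are certain coboundaries. For several other processes they obtained a positive answer when $f$ is generic in the sense of Baire.

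In 1939 Wiener \cite{Wiener} proved the ergodic theorem for averages over balls in $\RR^d$. The one-dimensional results above rely on the fact that a long interval is a union of shorter ones, and balls have no such property. As far as we know, even the analogue of Kesten's statement has not been established for $d\geq 2$. Moreover, the answer depends on the shape of the averaging sets: we shall see in Section \ref{sec:cubes} that for cubes Hal\'asz's statement fails when $d\geq2$, and Kesten's when $d\geq 3$. In this note we answer the fluctuation question for Wiener's averages, for every $f$. We say that a function of $r$ \emph{changes sign infinitely often} if it takes both strictly positive and strictly negative values for arbitrarily large $r$.

\begin{theorem}\label{thm:1}
Let $d\geq1$, let $(T_x)$ be a jointly measurable, measure preserving, ergodic action of $G=\RR^d$ or $G=\ZZ^d$ on a probability space, and let $f$ be a real integrable function of mean zero which is not almost surely zero.
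\begin{enumerate}
\item If $G=\RR^d$, then $\int_{|x|\leq r}f(T_x\omega)\,dx$ almost surely changes sign infinitely often. In particular, it vanishes for arbitrarily large $r$.
\item If $G=\ZZ^d$, then almost surely $\sum_{|n|\leq r}f(T_n\omega)$ either changes sign infinitely often or vanishes for every $r>0$.
\end{enumerate}
\end{theorem}

The second alternative in (2) forces $f(\omega)=0$. It does occur, for instance when $f(T_n\omega)=\sin(2\pi n_1/3)$.

A natural approach would be to smooth the sums in $r$ and use the fact that they have mean zero. The difficulty is that eventual positivity is not evidently an invariant event. It gives information only at a set of centres of positive density, and large negative values could be hidden at the other centres. Our proof goes through the Poisson integral $u(x,y)$ of the function $x\mapsto f(T_x\omega)$. We show that if a signed integral of the sums is comparable to the corresponding absolute integral at a set of centres of positive density, then $u$ has constant sign in a whole cone
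\[
\{(x,y):\ |x|\leq y,\ y\geq y_0\}.
\]
We then show, by the minimum principle, that this is incompatible with stationarity.

The argument gives more than Theorem \ref{thm:1}. Given an action of $\RR^d$ as above, call $\xi=\xi^1-\xi^2$ a \emph{centred stationary measure} if $\xi^1,\xi^2$ are locally finite non-negative random measures on $\RR^d$ with
\[
\xi^i_{T_x\omega}(\,\cdot\,)=\xi^i_\omega(\,\cdot\,+x),\qquad \EE\,\xi^1([0,1)^d)=\EE\,\xi^2([0,1)^d)=\rho<\infty .
\]
Write $B(x,r)$ for the closed ball and $S(x,r)=\xi(B(x,r))$.

\begin{theorem}\label{thm:2}
Let $\xi$ be a centred stationary measure. Almost surely, the following holds for every $x\in\RR^d$ such that $S(x,\cdot)$ is not identically zero. The function $S(x,\cdot)$ changes sign infinitely often, and for every integer $k\geq0$,
\begin{equation}\label{eq:balance}
\liminf_{R\to\infty}\ \frac{\big|\int_0^R S(x,r)\,r^{2k+1}\,dr\big|}{\int_0^R |S(x,r)|\,r^{2k+1}\,dr}=0 .
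\end{equation}
\end{theorem}

Thus the positive and negative parts of $S$ have asymptotically equal mass along a sequence of radii. For example, if $\alpha\geq0$ and $\int_0^R|S(x,r)|r\,dr\gg R^{2+\alpha}$ for large $R$, then $S(x,r)=\Omega_\pm(r^\alpha)$. The exceptional event in Theorem \ref{thm:2} does not depend on the centre. This has no counterpart for the one-sided intervals of Birkhoff's theorem, as $\int_0^r\sin t\,dt\geq0$ shows.

\begin{corollary}\label{cor}
Let $\Pi$ be a stationary ergodic point process in $\RR^d$ of intensity one. Almost surely, for every $x\in\RR^d$, the difference $\Pi(B(x,r))-|B(x,r)|$ changes sign infinitely often, and there are infinitely many integers $n$ such that the ball of volume $n$ centred at $x$ contains exactly $n$ points of $\Pi$.
\end{corollary}

If the radius is regarded as time, Corollary \ref{cor} says that the counting error is recurrent around every centre. No mixing, isotropy or second moment is assumed.

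\section{Proof of the main result}

We prove Theorem \ref{thm:2} first and deduce the other statements at the end of the section.

We use Wiener's theorem in the following form: if $g$ is integrable and $Q$ is a fixed ball, then the average of $g(T_x\omega)$ over $x\in RQ$ tends to $\EE g$ almost surely as $R\to\infty$. The ball need not be centred at the origin, since these averages are dominated by a constant multiple of Wiener's maximal function and the sets $RQ$ are asymptotically invariant; see \cite{Wiener} and \cite[Chapter 6]{Krengel}. Taking $g=\xi^i(B(0,1))$ gives, almost surely,
\begin{equation}\label{eq:erg}
\xi^i(B(0,r))=(\rho+o(1))|B(0,r)|\qquad(r\to\infty,\ i=1,2).
\end{equation}
This event is invariant, and we discard its complement. Then $|S(x,r)|\ll_\omega(1+|x|+r)^d$ and $S(0,r)=o(r^d)$.

For an integer $k\geq0$ put $a_k=d+2k+2$ and $q_k=(a_k+1)/2$. For $x\in\RR^d$ and $y>0$ define
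\[
u_k(x,y)=y\int_0^\infty\frac{S(x,r)\,r^{2k+1}}{(y^2+r^2)^{q_k}}\,dr,\qquad
v_k(x,y)=y\int_0^\infty\frac{|S(x,r)|\,r^{2k+1}}{(y^2+r^2)^{q_k}}\,dr .
\]
These functions are continuous by dominated convergence, since only countably many spheres with a given centre carry mass. By Fubini's theorem,
\[
u(x,y):=u_0(x,y)=\frac1{d+1}\int_{\RR^d}\frac{y\,d\xi(z)}{(y^2+|x-z|^2)^{(d+1)/2}}
\]
is a constant multiple of the Poisson integral of $\xi$. Hence $u$ is harmonic in the half-space $y>0$. The substitution $r=ys$ shows that
\begin{equation}\label{eq:apriori}
v_k(x,y)\leq v_0(x,y)\ll_\omega1\quad(|x|\leq 6y,\ y\geq\tfrac12),\qquad \lim_{y\to\infty}u(0,y)=0 .
\end{equation}
We also have
\begin{equation}\label{eq:scaled}
y^{a_k}u_k(x,y)=\int_0^\infty S(x,r)\,r^{2k+1}(1+r^2/y^2)^{-q_k}\,dr,
\end{equation}
and similarly for $v_k$. Therefore $y^{a_k}v_k(x,y)$ is non-decreasing in $y$, and
\begin{equation}\label{eq:rec}
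\partial_y\big(y^{a_k}u_k\big)=(a_k+1)\,y^{a_k-1}u_{k+1}.
\end{equation}
In particular, $u_k$ is obtained by applying to $u$ a polynomial in $y\partial_y$ with constant coefficients.

For integers $k\geq0$ and $j\geq1$ consider the closed set
\[
E_{k,j}=\big\{x\in\RR^d:\ v_k(x,1)\geq 1/j,\ \text{ and }\ u_k(x,y)\geq v_k(x,y)/j\ \text{ for all }y\geq j\big\}.
\]
Our aim is to show that these sets are almost surely empty.

\subsection{Some results for a fixed measure}
In this subsection $\omega$ is fixed. For a closed set $E\subset\RR^d$ write $E^+=E+B(0,1)$. We call $E$ \emph{well spread} if there is $\gamma>0$ such that, for each $\epsilon\in(0,1)$ and all $R\geq R_0(\epsilon)$,
\[
|E^+\cap B(x,\epsilon R)|\geq\gamma\,|B(x,\epsilon R)|\qquad\text{whenever }|x|\leq R .
\]
Such a set may be discrete, but it controls polynomials of moderate degree.

\begin{lemma}\label{lem:remez}
Let $E$ be well spread. There is $K\geq2$, depending only on $d$ and $\gamma$, with the following property. For each $\epsilon\in(0,1)$, all $R\geq R_1(\epsilon)$, all $|x|\leq R$, and every real polynomial $P$ of degree at most $N\leq\sqrt R$,
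\[
|P(x)|\leq K^N\sup\{|P(z)|:\ z\in E\cap B(x,2\epsilon R)\}.
\]
\end{lemma}

\begin{proof}
We need two known results. The inequality of Brudnyi and Ganzburg \cite{BG} states that if $Z$ is a subset of positive measure of a convex body $Q\subset\RR^d$ and $\deg P\leq N$, then
\[
\sup_Q|P|\leq\big(4d|Q|/|Z|\big)^N\sup_Z|P| .
\]
Wongkew's theorem \cite{Wongkew} states that if $V$ is the zero set of a non-zero real polynomial of degree at most $D$, then the points within distance $1$ of the part of $V$ lying in a ball of radius $\ell$ form a set of measure $O_d(\sum_{i=1}^dD^i\ell^{d-i})$.

Let $Q=B(x,\epsilon R)$ with $R$ large, so that $\epsilon R\geq 1$ and $E\cap B(x,2\epsilon R)$ is non-empty. Let $\eta$ be the supremum in the statement. We may assume that $P$ is not constant. Each $z\in Q\cap E^+$ is within distance $1$ of a point of $B(x,2\epsilon R)$ at which $|P|\leq\eta$. By the intermediate value theorem, either $|P(z)|\leq\eta$, or $z$ is within distance $1$ of a zero of $P^2-\eta^2$ in $B(x,2\epsilon R)$. The points of the second kind have measure $O_d(R^{d-1/2})$ by Wongkew's theorem. Hence, for large $R$, we have $|P|\leq\eta$ on a subset of $Q$ of measure at least $\gamma|Q|/2$. The lemma follows with $K=8d/\gamma$.
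\end{proof}

For the next two lemmas fix $k$ and $j$, and assume that $E=E_{k,j}$ is well spread. Implied constants may depend on $d,k,j$ and $\omega$, but on nothing else. Put
\[
W_R=\{(x,y):\ |x|\leq3R,\ R/2\leq y\leq2R\},\qquad m(R)=\max_{W_R}|u| .
\]
The interior estimates for derivatives of harmonic functions give
\begin{equation}\label{eq:interior}
|u_i(x,R)|\ll m(R)\qquad(|x|\leq2R,\ 0\leq i\leq k).
\end{equation}
At a fixed point $x_0\in E$ we have $u_k(x_0,R)\geq v_k(x_0,R)/j\geq R^{-a_k}/j^2$ for $R\geq j$. Together with \eqref{eq:apriori} and \eqref{eq:interior}, this shows that for large $R$,
\begin{equation}\label{eq:msize}
R^{-a_k}\ll m(R)\ll1 .
\end{equation}

\begin{lemma}\label{lem:down}
Let $A=a_k+1$. For each $\delta\in(0,1)$ and all $R\geq R_2(\delta)$,
\[
|u(x,y)|\ll (R/y)^A\,m(R)\qquad(|x|\leq R,\ \delta R\leq y\leq R).
\]
The implied constant does not depend on $\delta$.
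\end{lemma}

\begin{proof}
Write $(1-\tau)^{-q_k}=\sum_{n\geq0}b_n\tau^n$, so that $1\leq b_n\ll(n+1)^{q_k}$. For $-1<\tau<1$ we have
\begin{equation}\label{eq:series}
\frac{u_k(z,R\sqrt{1-\tau})}{\sqrt{1-\tau}}=\sum_{n\geq0}c_n(z)\tau^n,
\end{equation}
where
\[
c_n(z)=b_nR\int_0^\infty\frac{S(z,r)\,r^{2k+1}}{(R^2+r^2)^{q_k}}\Big(\frac{R^2}{R^2+r^2}\Big)^n dr .
\]
Clearly $|c_n(z)|\leq b_nv_k(z,R)$. Take $R\geq j$. By \eqref{eq:apriori},
\begin{equation}\label{eq:crude}
|c_n(z)|\ll b_n\qquad(|z|\leq2R),
\end{equation}
while the definition of $E$ and \eqref{eq:interior} give
\begin{equation}\label{eq:onE}
|c_n(z)|\leq jb_nu_k(z,R)\ll b_n\,m(R)\qquad(z\in E,\ |z|\leq2R).
\end{equation}
We now transfer \eqref{eq:onE}, with a small exponential loss, to every centre $|x|\leq R$.

A harmonic function bounded by $1$ in a ball of radius $s$ in $\RR^{d+1}$ extends holomorphically to the concentric complex ball of radius $s/C_d$, and is bounded there by $C_d$. Apply this to $u$ in the ball of radius $R/2$ about $(x,R)$, and use Cauchy's inequalities to pass to $u_k$. We obtain $\sigma=\sigma(d)\in(0,1/2)$ such that the left side of \eqref{eq:series} is holomorphic and $O(m(R))$ on
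\[
\{(z,\tau)\in\CC^d\times\CC:\ |z-x|\leq\sigma R,\ |\tau|\leq\sigma\}.
\]
Hence $c_n$ is holomorphic and $O(\sigma^{-n}m(R))$ in the complex ball $|z-x|\leq\sigma R$.

Choose $\theta\in(0,1)$ and then $\epsilon\in(0,\sigma/4)$ so small that
\[
K^\theta\leq1+\delta^2/2,\qquad(2\epsilon/\sigma)^\theta\leq\sigma .
\]
This is possible because $K$ does not depend on $\epsilon$. Let $n\leq\sqrt R$, and let $P$ be the Taylor polynomial of $c_n$ at $x$ of degree $N=\lfloor\theta n\rfloor$. For $z\in B(x,2\epsilon R)$, Cauchy's inequalities on the complex line through $x$ and $z$ give
\[
|c_n(z)-P(z)|\ll\sigma^{-n}(2\epsilon/\sigma)^{N+1}m(R)\leq m(R).
\]
By \eqref{eq:onE}, $|P|\ll b_nm(R)$ on $E\cap B(x,2\epsilon R)$. Since $P(x)=c_n(x)$, Lemma \ref{lem:remez} yields, for $R\geq R_1(\epsilon)$,
\begin{equation}\label{eq:offE}
|c_n(x)|\ll K^{\theta n}b_n\,m(R)\qquad(|x|\leq R,\ n\leq\sqrt R).
\end{equation}

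Let $y=tR$ with $\delta\leq t\leq1$, and put $\tau=1-t^2$. Then $K^\theta\tau\leq1-t^2/2$. Inserting \eqref{eq:offE} and \eqref{eq:crude} into \eqref{eq:series}, we find that
\[
|u_k(x,y)|\ll m(R)\sum_{n\geq0}b_n(1-t^2/2)^n+\sum_{n>\sqrt R}b_n(1-\delta^2)^n .
\]
The first sum equals $2^{q_k}t^{-A}$. For fixed $\delta$ the second decays faster than any power of $R$, so by \eqref{eq:msize} it is at most $m(R)$ once $R$ is large. This proves the required bound with $u_k$ in place of $u$.

Finally, for $0\leq i<k$, equation \eqref{eq:rec} gives
\[
y^{a_i}u_i(x,y)=R^{a_i}u_i(x,R)-(a_i+1)\int_y^Rs^{a_i-1}u_{i+1}(x,s)\,ds .
\]
As $a_i<A$, this and \eqref{eq:interior} carry the bound from $u_{i+1}$ to $u_i$, and hence to $u_0=u$.
\end{proof}

\begin{remark}
The bound \eqref{eq:onE} is the step on which the theorems of Pringsheim and Landau rest. Comparing a signed transform with an absolute one is also how Aymone, Heap and Zhao \cite{AHZ} detect sign changes for random multiplicative functions, where no analytic continuation is available. The passage from \eqref{eq:onE} to \eqref{eq:offE} is a quantitative form of the classical argument for separately analytic functions; see \cite{Siciak}.
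\end{remark}

\begin{lemma}\label{lem:cone}
There is $y_0$ such that $u(x,y)>0$ whenever $y\geq y_0$ and $|x|\leq y$.
\end{lemma}

\begin{proof}
Let $M=8(d+1)$ and $\varphi(R)=m(R)R^{-M}$. This function is continuous. By \eqref{eq:msize}, it is positive for large $R$ and tends to zero. Call $R$ a \emph{record} if $\varphi(R')\leq\varphi(R)$ for all $R'\geq R$. We claim that every sufficiently large record satisfies
\begin{equation}\label{eq:claim}
u>0\ \text{ on }W_R\qquad\text{and}\qquad\varphi(R/2)>\varphi(R).
\end{equation}

Suppose that \eqref{eq:claim} fails along a sequence of records $R_n\to\infty$, and put
\[
g_n(x,y)=u(R_nx,R_ny)/m(R_n).
\]
Fix $L\geq1$ and $\delta\in(0,1)$. Since $m(LR_n)\leq L^Mm(R_n)$, Lemma \ref{lem:down} with $R=LR_n$ shows that, for large $n$,
\[
|g_n(x,y)|\ll L^{A+M}y^{-A}\qquad(|x|\leq L,\ \delta L\leq y\leq L).
\]
Every compact subset of the half-space lies in such a region. After passing to a subsequence, $g_n$ therefore converges locally uniformly, with all derivatives, to a harmonic function $U$. We have $\max_{W_1}|U|=1$ and, since the implied constant is independent of $\delta$,
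\begin{equation}\label{eq:Ugrowth}
|U(x,y)|\ll L^{A+M}y^{-A}\qquad(|x|\leq L,\ 0<y\leq L).
\end{equation}

Define $U_0=U,U_1,\dots,U_k$ by the recursion \eqref{eq:rec}. The operator $y\partial_y$ commutes with dilations, so $U_k$ is the locally uniform limit of $u_k(R_nx,R_ny)/m(R_n)$. As $E$ is well spread, every $x\in\RR^d$ is a limit of points $x_n/R_n$ with $x_n\in E$. For fixed $y>0$ and large $n$ we have $u_k(x_n,R_ny)\geq0$. Hence $U_k\geq0$ throughout the half-space.

To deduce that $U\geq0$, take a non-negative $\psi\in C_c^\infty(\RR^d)$ and put $h_i(y)=\int U_i(x,y)\psi(x)\,dx$. By harmonicity and \eqref{eq:Ugrowth}, for each integer $l\geq0$,
\[
h_0^{(2l)}(y)=\int U(x,y)\,(-\Delta_x)^l\psi(x)\,dx=O_{l,\psi}(y^{-A})\qquad(0<y\leq1).
\]
The exponent does not depend on $l$. Taking $l$ large and integrating repeatedly from $y=1$, we see that every derivative of $h_0$ is bounded on $(0,1]$. Thus each $h_i$ is bounded there, and \eqref{eq:rec} gives
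\[
y^{a_i}h_i(y)=(a_i+1)\int_0^ys^{a_i-1}h_{i+1}(s)\,ds\qquad(0\leq i<k).
\]
Since $h_k\geq0$, it follows that $h_0\geq0$. As $\psi$ was arbitrary, $U\geq0$. Since $U$ is not identically zero, $U>0$.

A positive harmonic function in the half-space satisfies $|\nabla\log U(x,y)|\leq(d+1)/y$. Points $X=(x,y)$ of $W_1$ satisfy $|X|\leq7y$, so integration along the segment from $X/2$ to $X$ gives $U(X/2)\geq2^{-7(d+1)}U(X)$. Consequently
\[
\lim_{n\to\infty}\frac{m(R_n/2)}{m(R_n)}=\max_{W_{1/2}}U\geq2^{-7(d+1)}>2^{-M}.
\]
Also $g_n>0$ on $W_1$ for large $n$. So \eqref{eq:claim} holds for large $n$ after all, and the claim is proved.

Now let $y$ be large, and let $R\geq y$ be a point where $\varphi$ attains its maximum on $[y,\infty)$. Then $R$ is a record. The second part of \eqref{eq:claim} forces $R/2<y$. Hence $(x,y)\in W_R$ whenever $|x|\leq y$, and the first part gives $u(x,y)>0$.
\end{proof}

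\subsection{Some results for stationary measures}
We now let $\omega$ vary. Replacing $\omega$ by $T_z\omega$ replaces $u_k(x,y)$ by $u_k(x+z,y)$, and similarly for $v_k$. The next proof uses the sawtooth domain and comparison function from Calder\'on's local Fatou theorem \cite{Calderon}.

\begin{lemma}\label{lem:nocone}
The conclusion of Lemma \ref{lem:cone} cannot hold for almost every $\omega$.
\end{lemma}

\begin{proof}
Suppose that it does. Let $p_t$ be the Poisson kernel of the half-space, normalised to have integral $1$. Let $\beta=\int_{|z|<t}p_t(z)\,dz\in(0,1)$, which is independent of $t$. Choosing first $h$ large and then $c>0$ small, we can arrange that the event
\[
\mathcal G=\big\{u(0,h)\geq c,\ \text{ and }\ u(x,y)\geq0\text{ whenever }y\geq h+|x|\big\}
\]
has probability greater than $1-\beta$. The random set $F=\{z:T_z\omega\in\mathcal G\}$ is closed, because $u$ is continuous. For $y>h$ put
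\[
w(x,y)=\int_{\RR^d\setminus F}p_{y-h}(x-z)\,dz .
\]
Then $\EE\,w(0,y)=1-\PP(\mathcal G)<\beta$ for every $y>h$. We shall contradict Fatou's lemma by showing that, for every $\omega$,
\begin{equation}\label{eq:w}
\liminf_{y\to\infty}w(0,y)\geq\beta .
\end{equation}

If $F$ is empty then $w=1$, and \eqref{eq:w} is clear. Otherwise consider
\[
D=\{(x,y):\ y>h+\operatorname{dist}(x,F)\},\qquad H=u+\frac c\beta\,w-c .
\]
By the definition of $\mathcal G$ we have $u\geq0$ on $\overline D$. Thus $H$ is harmonic in $D$ and $H\geq-c$ there. Let $(x,y)\in\partial D$. If $y=h$, then $x\in F$ and $u(x,h)\geq c$. If $y>h$, then the open ball of radius $y-h$ about $x$ misses $F$, and so $w(x,y)\geq\beta$. In both cases the lower limit of $H$ at $(x,y)$ from inside $D$ is non-negative.

The function $\Phi(x,y)=\sum_{l=1}^d\operatorname{Re}\,(y+ix_l)^{1/2}$ is positive and harmonic in the half-space, and tends to infinity with $|(x,y)|$. The minimum principle therefore gives $H+\epsilon\Phi\geq0$ in $D$ for every $\epsilon>0$, whence $H\geq0$. The point $(0,y)$ lies in $D$ for large $y$, and $u(0,y)\to0$ by \eqref{eq:apriori}. This proves \eqref{eq:w}.
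\end{proof}

\begin{lemma}\label{lem:empty}
For all $k\geq0$ and $j\geq1$, the set $E_{k,j}$ is almost surely empty.
\end{lemma}

\begin{proof}
Write $E=E_{k,j}$, and let $\mathcal A$ be the event that $E$ meets $B(0,1)$. It suffices to use rational $y$ in the definition of $E$. So $E$ is defined by countably many non-strict inequalities between functions which are continuous in $x$ and measurable in $\omega$. By compactness of the ball, $\mathcal A$ is measurable. Moreover, $x\in E^+$ if and only if $T_x\omega\in\mathcal A$.

Suppose that $\PP(\mathcal A)>0$. By Wiener's theorem, almost surely $|E^+\cap RQ|/|RQ|\to\PP(\mathcal A)$ for all balls $Q$ with rational centre and radius. Given $\epsilon\in(0,1)$, there is a finite family of such balls, of radius at least $\epsilon/2$, such that every ball $B(x,\epsilon)$ with $|x|\leq1$ contains one of them. Hence $E$ is almost surely well spread, with $\gamma=2^{-d-1}\PP(\mathcal A)$. Lemma \ref{lem:cone} then applies for almost every $\omega$, contradicting Lemma \ref{lem:nocone}.

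Thus $\PP(\mathcal A)=0$. The lemma follows by stationarity, on covering $\RR^d$ with countably many unit balls.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Lemma \ref{lem:empty}, almost surely all the sets $E_{k,j}$ are empty, both for $\xi$ and for $-\xi$. Fix such an $\omega$, and a centre $x$ for which $S(r)=S(x,r)$ is not identically zero. Since $S$ is right-continuous, it is non-zero on an interval. In particular $v_k(x,1)>0$ for every $k$. Put
\[
I_k(R)=\int_0^RS(r)r^{2k+1}\,dr,\qquad J_k(R)=\int_0^R|S(r)|r^{2k+1}\,dr .
\]

Suppose that \eqref{eq:balance} fails for some $k$. As $I_k$ is continuous, it then has constant sign for large $R$. Replacing $\xi$ by $-\xi$ if necessary, we find $\kappa>0$ and $R_0$ such that $I_k(R)\geq2\kappa J_k(R)>0$ for $R\geq R_0$. Let $\mu_y$ be the probability measure on $(0,\infty)$ with $\mu_y((r,\infty))=(1+r^2/y^2)^{-q_k}$. By \eqref{eq:scaled} and Fubini's theorem,
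\[
y^{a_k}\big(u_k(x,y)-\kappa v_k(x,y)\big)=\int_0^\infty\big(I_k(R)-\kappa J_k(R)\big)\,d\mu_y(R).
\]
The integrand is bounded on $(0,R_0]$ and is at least $\kappa J_k(R_0)>0$ beyond $R_0$. Since $\mu_y((0,R_0])\to0$, the integral is positive for all large $y$. So $x\in E_{k,j}$ for large $j$, a contradiction. This proves \eqref{eq:balance}.

Now suppose that $S$ does not change sign infinitely often, say $S(r)\geq0$ for $r\geq r_0>0$. Then $J_k-I_k$ is constant on $[r_0,\infty)$. By \eqref{eq:balance} we must have $J_k(\infty)<\infty$ and $I_k(\infty)=0$, for every $k$. Hence
\[
\int_{r_0}^\infty S(r)\,(r/r_0)^{2k}\,r\,dr\leq\int_0^{r_0}|S(r)|\,r\,dr\qquad(k\geq0).
\]
Letting $k\to\infty$ shows that $S=0$ almost everywhere on $(r_0,\infty)$. It follows that $rS(r)$ is orthogonal on $[0,r_0]$ to every polynomial in $r^2$. By Weierstrass's theorem, $S=0$ almost everywhere there too. This contradicts the choice of $x$.
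\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
For (1), take $d\xi^1=f^+(T_x\omega)\,dx$ and $d\xi^2=f^-(T_x\omega)\,dx$. These measures are locally finite on an invariant set of full probability. By Theorem \ref{thm:2}, we need only show that the event $S(0,\cdot)\equiv0$ is null. Suppose it is not. Then, by the ergodic theorem, almost surely $S(x,\cdot)\equiv0$ for all $x$ in a set of positive Lebesgue measure. For these $x$ we have $u(x,y)=0$ for all $y$, and so $u\equiv0$ by real analyticity. Letting $y\to0$ gives $\xi=0$. Thus $f=0$ almost surely, contrary to assumption. The zeros exist because $S(0,\cdot)$ is continuous.

For (2), let $\RR^d$ act on pairs $(\omega,t)$, with $t$ independent of $\omega$ and uniform in $[0,1)^d$, by
\[
(\omega,t)\mapsto\big(T_{\lfloor t+x\rfloor}\omega,\ \{t+x\}\big).
\]
Here integer and fractional parts are taken coordinatewise. This suspension is ergodic, and $\xi=\sum_{n\in\ZZ^d}f(T_n\omega)\delta_{n-t}$ is a centred stationary measure. Apply Theorem \ref{thm:2} at the centre $x=-t$.
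\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\xi^1=\Pi$, and let $\xi^2$ be Lebesgue measure. Since $\Pi$ is integer valued, $S(x,\cdot)$ is never identically zero. So, almost surely, it changes sign infinitely often for every $x$. Given $r_1$ with $S(x,r_1)>0$, let $r_2=\inf\{r>r_1:S(x,r)\leq0\}$. By right-continuity, $r_2>r_1$ and $S(x,r_2)\leq0$. As $S(x,\cdot)$ has only upward jumps, also $S(x,r_2)\geq0$. Hence $\Pi(B(x,r_2))=|B(x,r_2)|$, and $r_2$ can be taken arbitrarily large.
\end{proof}

\section{Ergodic sums over cubes}\label{sec:cubes}

A linear change of variables extends our results to ellipsoids centred at the origin. One might expect the same for cubes, which are the usual averaging sets for actions of $\ZZ^d$. The positivity of the Fej\'er kernel shows otherwise.

Let $d\geq2$ and $\alpha=(2^{1/4},2^{1/2},2^{3/4})$. The numbers $1,\alpha_1,\alpha_2,\alpha_3$ form a basis of a real quartic field, so $\alpha$ is badly approximable \cite[Chapter II]{Schmidt}. That is, $\max_l\|N\alpha_l\|\gg N^{-1/3}$ for $N\geq 1$, where $\|\cdot\|$ is the distance to the nearest integer. On $(\RR/\ZZ)^3$ put
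\[
T_n\omega=\omega+(n_1-n_2)\alpha,\qquad f(\omega)=\sum_{l=1}^3\cos2\pi\omega_l .
\]
This action of $\ZZ^d$ is ergodic, and $f$ has mean zero. Taking the product with a Bernoulli action makes it free as well. If $I$ is any set of $N$ consecutive integers, then
\[
\sum_{n\in I^d}f(T_n\omega)=N^{d-2}\sum_{l=1}^3\cos(2\pi\omega_l)\,\frac{\sin^2\pi N\alpha_l}{\sin^2\pi\alpha_l}.
\]
On the set where $\max_l\|\omega_l\|\leq1/6$, which has measure $1/27$, this is $\gg N^{d-8/3}$ for all $N\geq1$. So the sums over $[0,N)^d$, and those over $[-N,N]^d$, are all positive there. They tend to $+\infty$ when $d\geq3$.

Returning to balls, our proof gives no lower bound for the size of the oscillations. Beck's mean square estimates \cite{Beck} suggest the following problem, which we leave open.

\medskip
\noindent\textit{Question.} Let $d\geq2$ and let $\xi$ be a non-zero centred stationary measure. Is $S(0,r)=\Omega_\pm(r^{(d-1)/2})$ almost surely?

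\end{document}
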